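\documentclass[12pt]{article}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\one{\mathbf{1}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\tilde{\widetilde}
\def\epsilon{\varepsilon}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{defi}[thm]{\bf Definition}
\newtheorem{hyp}{\bf Hypothesis}

\title{Noisy KPP fronts in random media:\\ validity and breakdown of the Brunet--Derrida law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent {\bf Abstract:}
We compute the slowdown caused by a weak noise on the fronts of the equation
\[
\partial_t u=\partial_{xx}u+\xi(x)u(1-u)+\epsilon\sqrt{u(1-u)}\,\dot{\mathcal W},
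\]
where $\dot{\mathcal W}$ is a space-time white noise and the growth rate $\xi$ is i.i.d.\ on unit cells. Set $N=\epsilon^{-2}$. For $\xi\equiv1$, the Brunet--Derrida law says that the speed is lowered by $\pi^2/(\log N)^2$. We show that random media undergo a phase transition. In the first phase the slowdown is still of order $(\log N)^{-2}$, but its constant is the survival exponent of a Brownian motion in a Brownian tube, and exceeds the one predicted by the dispersion relation. In the second phase the law fails: the slowdown is at least of order $(\log\log N)^{-2}$, and we find its exact equivalent when the largest growth rate has positive probability.

\bigskip

\noindent {\bf R\'esum\'e :}
Nous calculons le ralentissement d\^u \`a un faible bruit de Wright--Fisher, d'intensit\'e $N^{-1/2}$, pour les fronts KPP en milieu al\'eatoire. Deux phases apparaissent. Dans la premi\`ere, il est d'ordre $(\log N)^{-2}$, avec une constante nouvelle. Dans la seconde, la loi de Brunet--Derrida est en d\'efaut et il est au moins d'ordre $(\log\log N)^{-2}$.

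\section{Introduction and preliminaries}

\subsection{Introduction}

Our subject is the stochastic equation
\begin{equation}\label{eqprinc}
\partial_t u=\partial_{xx}u+\xi(x)u(1-u)+\epsilon\sqrt{u(1-u)}\,\dot{\mathcal W},\qquad t>0,\ x\in\R .
\end{equation}
It describes the spread of a favourable gene, with local advantage $\xi(x)$, in a population of finite density. Throughout the paper we write
\[N=\epsilon^{-2},\qquad L=\log N.\]

When $\xi\equiv1$ and $\epsilon=0$, fronts travel at speed $2$ \cite{Fisher,KPP}. Brunet and Derrida \cite{BD} predicted that a weak noise acts like a cut-off at the level $u=1/N$, and lowers this speed by $\pi^2/L^2$. The effect of a cut-off was established in \cite{DPK}. For the stochastic equation, the speed was constructed by Mueller and Sowers \cite{MS} (see \cite{MMR} for strong noise), and the prediction was proved by Mueller, Mytnik and Quastel \cite{MMQ}. B\'erard and Gou\'er\'e \cite{BG} obtained the same law for branching random walks with selection. A finer theory was proposed in \cite{BDMM}, and partly confirmed for a particle system by Maillard \cite{Maillard}. In all these models the correction is of order $L^{-2}$, and its constant can be read off the dispersion relation of the linearized equation. The law is therefore regarded as universal for fronts of KPP type.

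Random media have been studied separately, with $\epsilon=0$. G\"artner and Freidlin \cite{GF,Freidlin} found the spreading speed. Gaussian fluctuations of the front were obtained in \cite{Nolen,CD,DS}, and the tightness of the maximum of the associated branching Brownian motion in \cite{CDO}. It is also known that a strong localized heterogeneity can destroy transition fronts \cite{NRRZ}.

\subsection{Notion of speed for noisy fronts}

Let $H_t$ be the heat kernel of $\partial_{xx}$, and also its semigroup. Given $\xi$, a \emph{solution} of (\ref{eqprinc}) is a continuous $[0,1]$-valued mild solution, defined on some space with filtration $(\cF_t)$. Solutions are obtained in the usual way from Lipschitz approximations of the noise coefficient \cite{Shiga,MMR}. Our results hold for all of them, so uniqueness plays no role. We write $u_t=u(t,\cdot)$, and $P,E$ refer to the noise, the medium being fixed.

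The initial datum $u_0$ always equals $1$ near $-\infty$ and $0$ near $+\infty$. We locate the front by its mass
\[m(t)=\int_\R\big(u(t,x)-u_0(x)\big)dx .\]

\begin{defi}
The \emph{lower and upper speeds} $v_\epsilon^-\leq v_\epsilon^+$ are the best constants such that, for almost every medium, every solution satisfies
\[v_\epsilon^-\leq\liminf_{t\to+\infty}\frac{E\,m(t)}{t}\leq\limsup_{t\to+\infty}\frac{E\,m(t)}{t}\leq v_\epsilon^+ .\]
\end{defi}

\subsection{Framework}

The closest earlier result concerns the homogeneous equation.

\begin{thm}\cite{MS,MMQ}\label{thmMMQ}
Assume that $\xi\equiv1$ and that $\epsilon$ is small. Then $t^{-1}\sup\{x,\ u(t,x)>0\}$ converges almost surely to a constant, which equals $2-\pi^2L^{-2}+O(L^{-3}\log L)$.
\end{thm}

Does this law survive in a spatially random medium, and if so with which constant? To our knowledge, not even the order of the correction was known. We show that the answer depends on the sign of one number $\Delta$ attached to the linearized equation. The usual prediction turns out to be wrong on both sides: in its constant if $\Delta<0$, and in its order if $\Delta>0$.

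Our barriers resemble those of the method used by Nadin \cite{Nadin} in space-time periodic media, which builds on \cite{BHKR,MR}. One confines the solution between barriers made of exponential solutions $h$ of the linearized equation. The upper barrier is $\min\{1,h\}$, and the lower one is a linear solution minus a correction that absorbs the nonlinearity. Below the minimal speed, one continues the family of exponentials until they oscillate, and keeps a single positive arch. We ask a compactly supported subsolution to fit between the levels $1/N$ and $1$. In a random medium it takes two different forms. If $\Delta<0$, it is the linear solution killed on two level curves of $h$. If $\Delta>0$, it is an arch that stays on a favourable island.

Several ideas are borrowed. Comparing a noisy front with problems killed on moving boundaries is the strategy of \cite{MMQ,BG}. Brownian walls were found by Mallein and Mi{\l}o\'s \cite{MM} for branching random walks in time-random environments. The two-wall exponent is due to Lv \cite{Lv} and was applied to that model in \cite{LvHong}. For space-random media, tilted path measures are used in \cite{Freidlin,CD,DS} and random barriers in \cite{Kriechbaum}. The competition between travelling and waiting on an island appears in \cite{GdH,Sznitman}.

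\subsection{Hypotheses}

\begin{hyp}\label{hypiid}
One has $\xi(x)=\xi_k$ on each cell $[k,k+1)$, $k\in\Z$. The $\xi_k$ are i.i.d., and their essential infimum and supremum satisfy $0<\xi_-\leq\xi_+<\infty$.
\end{hyp}

This is assumed everywhere. We write $\PP,\EE$ for the law of the medium, and we set
\[p=\PP(\xi_0=\xi_+),\qquad \cL=\partial_{xx}+\xi(x).\]
The positive constants $c,C$ may depend on the law of $\xi_0$ and on parameters that are fixed before $\epsilon$ tends to $0$. They depend neither on $\epsilon$ nor on the realization of the medium. The parameter $\epsilon$ is always small enough.

\subsection{The associated eigenvalue problem}

Take $\gamma>\xi_+$. When it is solved from right to left, the Riccati equation $b'=b^2-(\gamma-\xi)$ preserves and contracts the interval
\begin{equation}\label{boundb}
\sqrt{\gamma-\xi_+}\leq b\leq\sqrt{\gamma-\xi_-}.
\end{equation}
It thus has a unique solution on $\R$ that satisfies (\ref{boundb}). The value $b(x)$ is smooth in $\gamma$ and depends only on the medium to the right of $x$. Set $V(x)=V_\gamma(x)=\int_0^xb$. Then $\cL e^{-V}=\gamma e^{-V}$. We also set
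\[U=\partial_\gamma V,\qquad Y=\partial_\gamma^2V,\qquad W=V-\gamma U .\]
Differentiating the Riccati equation in $\gamma$ gives
\begin{equation}\label{eqUY}
U''-2bU'=-1,\qquad Y''-2bY'=2(U')^2,
\end{equation}
\begin{equation}\label{formU}
U'(x)=\int_x^\infty e^{-2(V(y)-V(x))}dy,\qquad Y'(x)=-2\int_x^\infty U'(y)^2e^{-2(V(y)-V(x))}dy .
\end{equation}
In particular $Y'$ is bounded and
\begin{equation}\label{boundU}
\frac1{2\sqrt{\gamma-\xi_-}}\leq U'\leq\frac1{2\sqrt{\gamma-\xi_+}} .
\end{equation}

The Lyapunov exponent $\mu(\gamma)=\EE V(1)$ satisfies $\mu'=\EE U(1)>0$ and $\mu''=\EE Y(1)<0$. The speed of G\"artner and Freidlin is
\[v_0=\inf_{\gamma>\xi_+}\frac{\gamma}{\mu(\gamma)} .\]
The function $\mu-\gamma\mu'$ is increasing, and positive for large $\gamma$ by (\ref{boundb}) and (\ref{boundU}). Let $\mu_0$ and $\mu_0'$ be the limits of $\mu$ and $\mu'$ as $\gamma\downarrow\xi_+$.

\begin{defi}
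Set $\Delta=\mu_0-\xi_+\mu_0'\in[-\infty,+\infty)$. The medium is \emph{ballistic} if $\Delta<0$, and \emph{hopping} if $\Delta>0$.
\end{defi}

In a ballistic medium, $v_0$ is reached at the unique $\gamma^*>\xi_+$ such that $\mu(\gamma^*)=\gamma^*\mu'(\gamma^*)$. This corresponds to the assumption on the velocity made in \cite{CD,DS}. In a hopping medium, $\mu_0'$ is finite, $p<1$ and $v_0=\xi_+/\mu_0$.

\subsection{Examples}

Both phases occur, already for media with two values.

\begin{prop}\label{examples}
1) If $\xi_+<2\xi_-$, the medium is ballistic.

2) If $\xi_+>2\xi_-$, if $\xi_0$ takes only the values $\xi_\pm$, and if $p>0$ is small enough, the medium is hopping.
\end{prop}

\noindent {\bf Proof.}
Set $b_0=\sqrt{\xi_+-\xi_-}$. By (\ref{boundb}) and (\ref{boundU}), $\Delta\leq(\xi_+-2\xi_-)/(2b_0)$. This proves 1).

If $\xi=\xi_-$ on $[x,y]$, the Riccati equation gives $b(x)\geq b_0\tanh(b_0(y-x))$ for all $\gamma>\xi_+$. Therefore, as $p\to0$,
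\[\liminf\mu_0\geq b_0,\qquad\limsup\,\sup_{\gamma>\xi_+}\EE e^{-2(V(y)-V(x))}\leq e^{-2b_0(y-x)}\quad(x<y).\]
Moreover $V$ increases by at least $\log\cosh b_0$ across each cell where $\xi=\xi_-$. So the last expectation is at most $Ce^{-c(y-x)}$, uniformly in $\gamma$ and in $p\leq1/2$. By (\ref{formU}) and dominated convergence, $\limsup\mu_0'\leq1/(2b_0)$. Hence $\liminf\Delta\geq(\xi_+-2\xi_-)/(2b_0)>0$. $\Box$

\section{Statement of the main results}

\subsection{The slowdown in ballistic media}

Assume that $\Delta<0$ and take $\gamma=\gamma^*$, so that $W$ has centered increments. Two variances are involved:
\[\sigma^2=-(\gamma^*)^2\mu''(\gamma^*),\qquad\varsigma^2=\lim_{n\to+\infty}\frac{\EE W(n)^2}{n}.\]
Let $B$ be a standard Brownian motion, with law $\bP$. Let $w$ be an independent Brownian motion of variance $\varsigma^2$. As $w$ stands for the medium, we also write $\EE$ for the average over $w$. Define
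\[Q_K(a)=\sup_{y\in\R}\bP\Big(|y+w_s+\sigma B_s|\leq\frac a2\ \hbox{for all}\ s\in[0,K]\Big),\]
\begin{equation}\label{defLambda}
\Lambda=\lim_{K\to+\infty}\frac{\EE[-\log Q_K(1)]}{K}.
\end{equation}
The limits that define $\varsigma$ and $\Lambda$ are shown to exist in Section \ref{secprelim}.

\begin{thm}\label{thmballistic}
Assume that $\Delta<0$. Then
\[\lim_{\epsilon\to0}\ (\log N)^2\,(v_0-v_\epsilon^\pm)=\frac{v_0}{\mu(\gamma^*)}\,\Lambda .\]
Moreover $\frac{\pi^2}2(\sigma^2+\varsigma^2)\leq\Lambda<\infty$, and $\varsigma>0$ unless $\xi$ is constant.
\end{thm}

\noindent {\bf Remark:} The formal argument of Brunet and Derrida solves $\gamma=v\mu(\gamma)$ with $\mathrm{Im}\,\gamma=\pi\gamma^*/L$. It leads to the same formula with $\pi^2\sigma^2/2$ in place of $\Lambda$, and so underestimates the slowdown in every non-constant ballistic medium. For $\xi\equiv1$ one has $\gamma^*=2$, $\mu(\gamma^*)=\sigma=1$ and $\varsigma=0$. The limit is then $\pi^2$, in agreement with Theorem \ref{thmMMQ}.

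\subsection{The slowdown in hopping media}

\begin{thm}\label{thmhopping}
Assume that $\Delta>0$. Then
\[\lim_{\epsilon\to0}\ (\log\log N)^2\,(v_0-v_\epsilon^\pm)=\frac{\Delta}{\mu_0^2}\,\pi^2(\log p)^2,\]
where the right-hand side is $+\infty$ if $p=0$.
\end{thm}

In this phase the front is driven by the growth on islands where $\xi=\xi_+$. The noise hides all the islands that lie further than $O(L)$ ahead. The longest visible one has length about $\ell=\log L/|\log p|$, and grows at the rate $\xi_+-\pi^2/\ell^2$ instead of $\xi_+$.

\bigskip

\noindent {\bf Remark:} We do not treat the borderline case $\Delta=0$, nor the exact order when $\Delta>0$ and $p=0$. We also do not prove that $v_\epsilon^-=v_\epsilon^+$ for fixed $\epsilon$.

\subsection{A cut-off principle}

Both theorems rest on a comparison with two noiseless problems. Let $\Phi_t$ be the flow of (\ref{eqprinc}) for $\epsilon=0$, acting on measurable functions with values in $[0,1]$. Fix $\alpha\in(0,1/100)$, and let $R$ be a positive integer.

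\emph{The upper scheme.} Start from $g_0=\one_{(-\infty,0]}$. Obtain $g_{n+1}$ from $\Phi_1g_n$ by replacing it with $0$ at all the points $x>0$ where it is at most $N^{-1-\alpha}$. Set $C_0=3/\sqrt{\xi_+}$, and let $\tau_+(R)$ be the largest integer $n\leq C_0R$ such that $g_n=0$ on $(R,+\infty)$.

\emph{The lower scheme.} Set
\[\eta=N^{-\alpha},\qquad\theta=N^{-1+3\alpha},\qquad\cT g=\big((1-\eta)\Phi_1g-\theta\big)_+ .\]
Say that $g$ is \emph{seeded} at $k\in\Z$ if $\int_k^{k+1}g\geq N^{-3/4}$. Let $\tau_-(R)$ be the first $n$ such that $\cT^n(\frac12\one_{[-L,L]})$ is seeded at $R$.

\begin{thm}\label{thmcutoff}
For $\epsilon$ small and for every integer $R\in[L,L^{10}]$,
\[\frac{(1-5L^{-4})R}{\EE\tau_-(R)+CL}\ \leq\ v_\epsilon^-\ \leq\ v_\epsilon^+\ \leq\ \frac{R}{(\EE\tau_+(R)-1)_+}.\]
\end{thm}

\section{Preliminaries}\label{secprelim}

We gather here the facts that we need about the flow, the exponential solutions and the exponent $\Lambda$.

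\subsection{More properties of the exponential solutions}

The flow $\Phi_t$ preserves order, and so does $\cT$. The maximum principle also gives, for $0\leq a\leq1$,
\begin{equation}\label{flow1}
H_tg\leq\Phi_tg\leq e^{t\cL}g,\quad\Phi_t(ag)\geq a\Phi_tg,\quad(\Phi_tg-\Phi_t\tilde g)_+\leq e^{\xi_+t}H_t(g-\tilde g)_+,
\end{equation}
\begin{equation}\label{flow2}
\Phi_tg\geq\exp\big(-\xi_+te^{\xi_+t}\|g\|_\infty\big)\,e^{t\cL}g .
\end{equation}
Taking expectations in (\ref{eqprinc}) yields
\begin{equation}\label{firstmoment}
H_tu_0\leq Eu_t\leq e^{\xi_+t}H_tu_0 .
\end{equation}
We often combine these bounds with $H_t\one_{(-\infty,0]}(x)\leq e^{t-x}$.

For $\gamma>\xi_+$, let $X$ be the diffusion $dX=-2b(X)ds+\sqrt2\,dB$, with law $\bP_x$ when it starts from $x$. Conjugating $\cL$ by $e^{-V}$ gives
\begin{equation}\label{doob}
e^{t\cL}(\psi e^{-V})(x)=e^{\gamma t-V(x)}\,\bE_x\psi(X_t)
\end{equation}
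for bounded $\psi$. By (\ref{eqUY}) and It\^o's formula,
\begin{equation}\label{martM}
M_s:=U(X_s)-U(x)+s=\sqrt2\int_0^sU'(X)dB,
\end{equation}
\begin{equation}\label{bracketM}
[M]_s=Y(X_s)-Y(x)-\sqrt2\int_0^sY'(X)dB .
\end{equation}
The phase $z(t,x)=V(x)-\gamma t$ therefore splits along backward paths as
\begin{equation}\label{phase}
z(t-s,X_s)=z(t,x)+Z_s,\qquad Z_s=W(X_s)-W(x)+\gamma M_s .
\end{equation}

\begin{lem}\label{lemwall}
1) Set $\delta=\gamma-\xi_+$. If two media coincide on $[x,x+n]$, the corresponding values of $W'(x)$ differ by at most $C\delta^{-1}e^{-n\sqrt\delta}$. Moreover $\mathrm{Var}\,W(n)\leq Cn\delta^{-2}$. Here $C$ is uniform for bounded $\gamma$.

2) Assume that $\Delta<0$ and $\gamma=\gamma^*$. Then $W$, read from right to left, is within a bounded distance of a martingale with bounded, stationary and ergodic increments of variance $\varsigma^2$. If $\xi_-<\xi_+$, then $\varsigma>0$.
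\end{lem}

\noindent {\bf Proof.}
1) Where the media coincide, $(b-\tilde b)'=(b+\tilde b)(b-\tilde b)$. Hence $|b-\tilde b|(x+y)\leq Ce^{-2(n-y)\sqrt\delta}$ for $0\leq y\leq n$. By (\ref{formU}), $|U'-\tilde U'|(x)\leq C(n+1)\delta^{-1/2}e^{-2n\sqrt\delta}$. This is the first claim. The increments $I_k=W(k+1)-W(k)$ are bounded by $C\delta^{-1/2}$, and $I_k$ is measurable with respect to $\mathcal G_k=\sigma(\xi_i,\ i\geq k)$. By independence,
\[\|\EE[I_0|\mathcal G_n]-\EE I_0\|_\infty\leq C\delta^{-1}e^{-n\sqrt\delta}.\]
Summing the covariances gives the second claim.

2) We use the decomposition of Gordin \cite{Gordin}. Now $\EE I_0=0$, so $S_k=\sum_{i<k}\EE[I_i|\mathcal G_k]$ is bounded. The variable $I_k+S_k-S_{k+1}$ is $\mathcal G_k$-measurable and has zero mean given $\mathcal G_{k+1}$. These are the required increments.

If $\varsigma=0$, then $W$ is bounded. On the other hand, the medium contains arbitrarily long stretches on which $\xi$ is arbitrarily close to $\xi_\pm$. Away from the right end of such a stretch, $W'$ is close to $(\gamma-2\xi_\pm)/(2\sqrt{\gamma-\xi_\pm})$. Both numbers must vanish, whence $\xi_-=\xi_+$. $\Box$

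\subsection{Brownian motion in a random tube}

\begin{lem}\label{lemsteer}
Let $a>0$ and $\rho\geq1$. Let $\Xi$ be an It\^o process issued from $0$, whose drift is bounded by $\rho/a$ and whose diffusion coefficient lies between two positive constants. Then the probability that $|\Xi|<a$ on $[0,t]$ is at least $\exp(-C\rho^2t/a^2)$.
\end{lem}

\noindent {\bf Proof.}
By scaling, take $a=1$. Set $r=1-\Xi^2$. As long as $r>0$, the drift of $r^2$ is at least $c(1-r)-C\rho r$, which is at least $-C'\rho^2r^2$. So $e^{C'\rho^2s}r_s^2$, stopped when $r$ vanishes, is a submartingale. It starts from $1$, and $r\leq1$. $\Box$

\bigskip

For the lower bound we need to control the endpoints. Set
\[q_K=\inf_{|y|\leq\alpha}\bP\Big(|y+w_s+\sigma B_s|<\frac12-4\alpha\ \hbox{on}\ [0,K],\ \ |y+w_K+\sigma B_K|<\alpha\Big).\]
The next lemma is essentially contained in \cite{Lv}. We include a short proof.

\begin{lem}\label{lemtube}
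The limit (\ref{defLambda}) exists, and $\frac{\pi^2}2(\sigma^2+\varsigma^2)\leq\Lambda<\infty$. Moreover
\[\lim_{K\to+\infty}\frac{\EE[-\log Q_K(a)]}K=\frac\Lambda{a^2},\qquad\limsup_{K\to+\infty}\frac{\EE[-\log q_K]}K\leq\frac\Lambda{(1-12\alpha)^2}.\]
\end{lem}

\noindent {\bf Proof.}
By the Markov property, $K\mapsto\EE[-\log Q_K(1)]$ is superadditive, so $\Lambda$ exists in $[0,\infty]$. By scaling, $Q_K(a)$ has the law of $Q_{K/a^2}(1)$. Next, $\EE Q_K(1)$ is at most the probability that a Brownian motion of variance $\sigma^2+\varsigma^2$ has range at most $1$ on $[0,K]$. This probability decays at the rate $\frac{\pi^2}2(\sigma^2+\varsigma^2)$, and Jensen's inequality gives the lower bound on $\Lambda$.

Let $\rho$ be the least integer such that $w$ oscillates by at most $\alpha/10$ on each subinterval of $[0,1]$ of length $1/\rho$. It has an exponential tail. Replace $w$ by its affine interpolation of step $1/\rho$ and apply Lemma \ref{lemsteer}. For all $y_0,y_1\in[-1,1]$, we find that $y_0+w+\sigma B$ stays within $\alpha/2$ of the segment from $y_0$ to $y_1$ during $[0,1]$, with probability at least $e^{-C\rho^2}$. Using this on successive unit intervals shows that $\Lambda<\infty$.

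Finally, pick a starting point $y^*$ that is optimal, up to a factor $2$, for the tube of width $1-12\alpha$ on $[1,K-1]$. Follow a segment from $y$ to $y^*$ during $[0,1]$, use that tube event during $[1,K-1]$, and follow a segment to $0$ during $[K-1,K]$. This gives $\EE[-\log q_K]\leq\EE[-\log Q_{K-2}(1-12\alpha)]+C$, with $C$ independent of $K$. $\Box$

\section{Proof of the cut-off principle}

\subsection{The upper bound}

The law of the medium is invariant under $x\mapsto-x$ and under integer shifts. In this subsection only, we may therefore let the front travel to the left, with $u_0=0$ on $(-\infty,0]$ and $u_0=1$ near $+\infty$. Set $N_+=2\xi_+N$ and
\[\cE(u,g)=1-\exp\big(-N_+\langle u,g\rangle\big),\qquad\langle u,g\rangle=\int_\R ug .\]
This quantity is nondecreasing and subadditive in $g$. The following inequality is a one-sided analogue of the self-duality known for branching noise \cite{HT}.

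\begin{lem}\label{lemdual}
If $0\leq g\leq1$ and $g=0$ near $+\infty$, then $E\,\cE(u_{t+1},g)\leq E\,\cE(u_t,\Phi_1g)$.
\end{lem}

\noindent {\bf Proof.}
Set $\varphi_s=\Phi_{t+1-s}g$. The process $\langle u_s,\varphi_s\rangle$ is integrable by (\ref{firstmoment}). Its drift is $\int\xi u\varphi(\varphi-u)$, and its quadratic variation has density $\epsilon^2\int u(1-u)\varphi^2$. Since $\epsilon^2N_+/2=\xi_+$, the drift of $\cE(u_s,\varphi_s)$ has the sign of
\[\int u\varphi\,\big(\xi(\varphi-u)-\xi_+\varphi(1-u)\big).\]
This is nonpositive, because $\varphi-u\leq\varphi(1-u)$. $\Box$

\bigskip

\noindent {\bf Proof of Theorem \ref{thmcutoff}, upper bound.}
Let $I$ be an interval of length $R$. Since $u\leq1$, and $y\leq2(1-e^{-y})$ on $[0,1]$, one has for $\rho\geq0$
\begin{equation}\label{smallpiece}
\langle u,\one_I\rangle\leq2R\,\cE(u,\one_I),\qquad\cE(u,\rho\one_I)\leq2RN_+\rho\,\cE(u,\one_I).
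\end{equation}
For $j\in\Z$, set $f_j(t)=E\,\cE(u_t,\one_{(-\infty,-jR]})$. Let $\tau_j$ be the value of $\tau_+(R)$ for the medium seen from $-jR$.

At each of its first $C_0R$ steps, the upper scheme removes from the interval $((k-1)R,kR]$, $k\geq1$, a function bounded by
\[\rho_k=\min\{N^{-1-\alpha},e^{(C-k)R}\}.\]
Run the scheme from $-jR$. At each step apply Lemma \ref{lemdual}, then subadditivity, then (\ref{smallpiece}) to the removed pieces. For $t\geq C_0R$ this gives
\[f_j(t)\leq f_{j-1}(t-\tau_j)+2RN_+\sum_{n=1}^{\tau_j}\sum_{k\geq1}\rho_kf_{j-k}(t-n).\]
For $t\leq C_0R$, (\ref{firstmoment}) gives $f_j(t)\leq Ae^{-jR}$, where $A=N_+e^{CR}\geq1$. Thus the numbers $\bar f_j=\sup_{t\geq0}e^{-t/R}f_j(t)\leq1$ satisfy
\[\bar f_j\leq\max\Big\{Ae^{-jR},\ e^{-\tau_j/R}\bar f_{j-1}+2C_0R^2N_+\sum_{k\geq1}\rho_k\bar f_{j-k}\Big\}.\]
As $L\leq R\leq L^{10}$, the number $\kappa=2C_0R^2N_+\sum_k\rho_ke^{C_0k}$ is at most $N^{-\alpha/2}$. Using $\tau_i\leq C_0R$, we get by induction on $j\geq0$
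\[\bar f_j\leq A(1+\kappa)^je^{-(\tau_1+\dots+\tau_j)/R}.\]
Now $R\kappa\leq1/2$. By the ergodic theorem, for almost every medium there is $A'<\infty$ such that
\[f_j(t)\leq A'\exp\Big(\frac{t-j(\EE\tau_+(R)-1)}R\Big)\quad\hbox{for all}\ j,t\geq0 .\]
By (\ref{smallpiece}), $E\,m(t)\leq O(1)+R\sum_{j\geq0}\min\{1,2f_j(t)\}$. If $\EE\tau_+(R)>1$, this is at most $Rt/(\EE\tau_+(R)-1)+O(1)$ as $t\to+\infty$. $\Box$

\subsection{Comparison with the lower scheme}

The front now travels to the right again, and $u_0=0$ on $[0,+\infty)$. The next two lemmas use the same process. Condition on $\cF_n$ and take $n$ as the origin of time, so that within their proofs $u_0$ is an arbitrary $[0,1]$-valued function. For $t\leq1$ and $x\in\R$, set $A_s=H_{t-s}u_s(x)$. Then $A_0=H_tu_0(x)$ and $A_t=u(t,x)$. By Jensen's inequality,
\begin{equation}\label{procA}
\begin{array}{l}
dA_s=\beta_sds+d\cN_s,\qquad0\leq\beta_s\leq\xi_+A_s(1-A_s),\\[3pt]
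d[\cN]_s\leq\epsilon^2(t-s)^{-1/2}A_s(1-A_s)ds .
\end{array}
\end{equation}
Here $\cN$ is a martingale, and $\cN_t$ is the stochastic integral in the mild formula for $u(t,x)$.

\begin{lem}\label{lemfollow}
For all integers $n,k\geq0$ and all $x\in\R$,
\[E\big[(\cT^ku_n-u_{n+k})_+(x)\,\big|\,\cF_n\big]\leq ke^{\xi_+k}\exp(-N^\alpha).\]
\end{lem}

\noindent {\bf Proof.}
Let $\|\cdot\|$ be the norm of $L^q(P)$, with $q=N^\alpha$. By Gronwall's lemma, $\sup_s\|A_s\|\leq C(A_0+\|\cN_t\|)$. The Burkholder--Davis--Gundy inequality for continuous martingales has a constant of order $\sqrt q$. So (\ref{procA}) gives $\|\cN_t\|^2\leq Cq\epsilon^2(A_0+\|\cN_t\|)$. Hence, for every $\kappa\in(0,1]$,
\[\|\cN_t\|\leq H_t\phi(x),\qquad\phi=\kappa u_0+Cq\epsilon^2/\kappa .\]
The bounded function $d_t(x)=\|u(t,x)-\Phi_tu_0(x)\|$ satisfies
\[d_t\leq\xi_+\int_0^tH_{t-s}d_s\,ds+H_t\phi,\]
so that $d_1\leq e^{\xi_+}H_1\phi$. With $\kappa=\eta e^{-\xi_+-1}$ we obtain $d_1\leq e^{-1}(\eta\Phi_1u_0+\theta)$. By Markov's inequality, $P(u(1,x)<\cT u_0(x))\leq e^{-q}$. This is the case $k=1$. The general case follows by induction, since $(\cT g-\cT\tilde g)_+\leq e^{\xi_+}H_1(g-\tilde g)_+$. $\Box$

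\bigskip

This comparison holds for a limited time only. To iterate it, we show that ground is never lost on average.

\begin{lem}\label{lemsubmart}
There is $a\in(0,1)$, depending only on $\xi_\pm$, such that $\chi(x)=\frac a2e^{-a|x|}$ satisfies, for all $n$ and $r\in\R$,
\[E[\chi*u_{n+1}(r)|\cF_n]-\chi*u_n(r)\geq c\iint_{|x-y|\leq1}\chi(r-x)\,u_n(x)(1-u_n(y))\,dxdy .\]
\end{lem}

\noindent {\bf Proof.}
The left-hand side equals
\[\chi*(H_1u_0-u_0)(r)+\int_0^1\chi*H_{1-t}E[\xi u_t(1-u_t)](r)\,dt .\]
Set $d\Omega=\chi(r-x)u_0(x)(1-u_0(y))dxdy$. We use repeatedly that $\chi(x+y)\geq e^{-a|y|}\chi(x)$. By symmetry, the first term is
\[\iint\big(\chi(r-y)-\chi(r-x)\big)H_1(x-y)u_0(x)(1-u_0(y))dxdy\geq-a\iint|x-y|H_1(x-y)\,d\Omega .\]
By (\ref{procA}), the drift of $A(1-A)$ is at least $-(\xi_++(t-s)^{-1/2})A(1-A)$. Hence
\[E[u_t(1-u_t)]\geq c\,H_tu_0\,H_t(1-u_0).\]
Keep only $t\in[3/4,1]$, and use $H_t(\cdot-x)H_t(\cdot-y)=H_{2t}(x-y)H_{t/2}(\cdot-\frac{x+y}2)$. The second term is then at least
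\[c\iint e^{-|x-y|-(x-y)^2/6}\,d\Omega,\]
with $c$ independent of $a$. For $a$ small, half of it absorbs the first term. $\Box$

\bigskip

We also need a rough spreading property of the scheme. An induction based on (\ref{flow1}) gives
\begin{equation}\label{schemeflow}
\cT^ng\geq(1-\eta)^n\Phi_ng-ne^{\xi_+n}\theta .
\end{equation}

\begin{lem}\label{lemfill}
There is $C_1$ such that, if $g$ is seeded at $k$, then $\cT^ng(x)\geq1-L^{-4}$ whenever $n\geq C_1(L+|x-k|)$.
\end{lem}

\noindent {\bf Proof.}
Take $k=0$. First, $\cT g\geq N^{-4/5}$ on $[-1,1]$. Choose $n_0$ such that $e^{\xi_-n_0}H_{n_0}\one_{[-1,1]}\geq4$ on $[-2,2]$. By (\ref{flow2}) and (\ref{schemeflow}), there is a constant $a_0>0$ such that, in every medium,
\[\cT^{n_0}(a\one_{[-1,1]})\geq2a\one_{[-2,2]}\qquad\hbox{for}\ N^{-4/5}\leq a\leq a_0 .\]
So the level $a_0$ is reached after $O(L)$ steps, and then spreads by one unit every $n_0$ steps. Once it covers $[x-L,x+L]$, run $n_1$ more steps, where $n_1$ is any integer in $[C\log L,C\log L+n_0]$. If $C$ is large, the flow brings the constant $a_0$ above $1-L^{-5}$ in time $n_1$. By (\ref{flow1}), truncating this constant outside $[x-L,x+L]$ changes the value at $x$ by less than $L^{-5}$. By (\ref{schemeflow}), replacing $\Phi_{n_1}$ with $\cT^{n_1}$ also costs less than $L^{-5}$. $\Box$

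\subsection{The lower bound}

\noindent {\bf Proof of Theorem \ref{thmcutoff}, lower bound.}
For $j\in\Z$, let $t_j$ be $\lceil2C_1L\rceil$ plus the value of $\tau_-(R)$ for the medium seen from $jR$. By Lemma \ref{lemfill}, $t_j\leq CR$, and $\cT^{t_j}g$ is seeded at $(j+1)R$ whenever $g$ is seeded at $jR$. Set
\[\vartheta=t_j/R\ \hbox{on}\ [jR,(j+1)R),\qquad\bar\vartheta=\EE t_0/R,\qquad G_n=E[\chi*u_n]-\chi*u_0 .\]
By Lemma \ref{lemsubmart}, $0\leq G_n\leq G_{n+1}\leq1$. Moreover $\int G_n=E\,m(n)$.

\emph{Step 1: growth of the weighted mass.} Set $T=\lceil RL^5\rceil$ and condition on $\cF_n$. By (\ref{firstmoment}), there is a largest site $k$ at which $u_n$ is seeded. Set $j_0=\lceil k/R\rceil+1$. Then $\chi*u_n\leq L^{-4}$ on $[j_0R,+\infty)$.

For $j\geq j_0$, the scheme issued from $u_n$ is seeded at $jR$ after at most $CR+t_{j_0}+\dots+t_{j-1}$ steps. Let $j_1$ be the largest $j$ such that $t_{j_0}+\dots+t_{j-1}\leq T-C'R$. If $C'$ is large, Lemma \ref{lemfill} gives $\cT^Tu_n\geq1-L^{-4}$ on $[(j_0-1)R,(j_1+1)R]$. As $T\leq L^{16}$, Lemma \ref{lemfollow} yields
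\[E[\chi*u_{n+T}|\cF_n]-\chi*u_n\geq1-4L^{-4}\quad\hbox{on}\ [j_0R,j_1R].\]
Elsewhere this difference is nonnegative, by Lemma \ref{lemsubmart}. The integral of $\vartheta$ over $[j_0R,j_1R]$ is at least $T-CR$. Summing over successive periods, we get for all $n$
\begin{equation}\label{weighted}
\int\vartheta G_n\geq(1-5L^{-4})(n-T).
\end{equation}

\emph{Step 2: removal of the weight.} In this step $\epsilon$ is fixed and constants may depend on $u_0$. Set $J_n=E\iint_{|x-y|\leq1}u_n(x)(1-u_n(y))dxdy$. Integrating Lemma \ref{lemsubmart} in $r$ and using (\ref{firstmoment}) gives $\sum_{k<n}J_k\leq CE\,m(n)\leq Cn$. So, for large $t$, there is an integer $n\in[t-\sqrt t,t]$ such that $J_n\leq C\sqrt t$.

The function $y\mapsto\|Eu_n(\cdot+y)-Eu_n\|_{L^1}$ is subadditive. Its integral over $[-1,1]$ is at most $2J_n$, because $|r-s|\leq r(1-s)+s(1-r)$ on $[0,1]^2$. It follows that
\[\|G_n(\cdot+y)-G_n\|_{L^1}\leq C(1+|y|)\sqrt t .\]
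By (\ref{firstmoment}), the integral of $G_n$ outside $[0,Ct]$ is bounded. Let $\vartheta_l(x)$ be the mean of $\vartheta$ over $[x,x+l]$, where $l\geq1$ is an integer. Then
\[\int\vartheta G_n\leq\int\vartheta_lG_n+Cl\sqrt t\leq\bar\vartheta\,E\,m(n)+\int_0^{Ct}|\vartheta_l-\bar\vartheta|+Cl\sqrt t .\]
By the ergodic theorem, $t^{-1}\int_0^{Ct}|\vartheta_l-\bar\vartheta|$ converges almost surely to a constant, and this constant tends to $0$ as $l\to+\infty$. Since $E\,m$ is nondecreasing, (\ref{weighted}) gives $\liminf E\,m(t)/t\geq(1-5L^{-4})/\bar\vartheta$. $\Box$

\section{The ballistic case}

We now prove Theorem \ref{thmballistic}. Here $\gamma=\gamma^*$, and $\mu,\mu',\mu''$ are evaluated at this point. We fix $K>2$ and cut the line into blocks of length $D=\lfloor KL^2\rfloor$.

\subsection{Study of the schemes in one block}

Recall that $z(t,x)=V(x)-\gamma t$. Set $\bar n=\lfloor V(D)/\gamma\rfloor$ and
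\[\Pi^+=\min\Big\{1,\ N^{-\alpha}+\sup_x\bP_x\big(-\alpha L<z(\bar n-k,X_k)<(1+\alpha)L\ \hbox{for}\ 0\leq k<\bar n\big)\Big\}.\]

\begin{lem}\label{lemblockup}
Set $n^+=\lfloor(V(D)-\log\Pi^+)/\gamma\rfloor$. If the steps of the upper scheme are applied to a function $g_0\leq\min\{1,e^{-V}\}$, then $g_{n^+}\leq\min\{1,e^{V(D)-V}\}$.
\end{lem}

\noindent {\bf Proof.}
Set $\psi_n=g_ne^{z(n,\cdot)}$. By (\ref{doob}), $\psi_{n+1}(x)\leq\bE_x\psi_n(X_1)$, and thus $\psi_n\leq1$. Let $n\geq1$. Where $z(n,x)\geq(1+\alpha)L$, the cut-off acts and $\psi_n(x)=0$. Where $z(n,x)\leq-\alpha L$, one has $\psi_n(x)\leq N^{-\alpha}$, since $g_n\leq1$. Stopping the chain $(X_k)$ when it enters one of these two regions gives $\psi_{\bar n}\leq\Pi^+$. As $n^+\geq\bar n$, we also have $\psi_{n^+}\leq\Pi^+$, which implies the claim. $\Box$

\bigskip

For the lower scheme, define
\[\Psi_n(x)=\bP_x\Big(|z(n-k,X_k)|\leq\big(\tfrac12-4\alpha\big)L\ \hbox{for}\ 0\leq k\leq n,\ \ |z(0,X_n)|\leq\alpha L\Big),\]
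\[\Pi^-=\inf\big\{\Psi_n(x),\ |V(x)-V(D)|\leq\alpha L,\ 0\leq\gamma n-V(D)\leq2\sqrt L\big\}.\]
Say that $g$ is \emph{ready} at $y$ if $g\geq N^{-1/2}e^{V(y)-V}$ on the set $\{|V-V(y)|\leq\alpha L\}$.

\begin{lem}\label{lemblocklow}
Set $n^-=\lceil(V(D)+\log(2/\Pi^-))/\gamma\rceil$ if $\Pi^-\geq e^{-\sqrt L}$, and $n^-=\lceil2C_1D\rceil$ otherwise. If $g$ is ready at $0$, then $\cT^{n^-}g$ is ready at $D$.
\end{lem}

\noindent {\bf Proof.}
A function that is ready at $0$ is seeded at $0$, so the second case follows from Lemma \ref{lemfill}. In the first case, set $h_n=N^{-1/2}e^{-z(n,\cdot)}$. In the tube $\{|z(n,\cdot)|\leq(\frac12-4\alpha)L\}$, one has $\theta/\eta\leq h_n\leq\eta$. We claim that
\[\underline g_n=(\Psi_n-C_2n\eta)_+\,h_n\]
is a subsolution of the scheme if $C_2$ is large. Indeed, $\underline g_n$ vanishes outside the tube, so $\underline g_n\leq\eta$. At a point $x$ of the tube at time $n+1$, (\ref{flow2}) and (\ref{doob}) give
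\[\cT\underline g_n(x)\geq(1-C\eta)e^{\cL}\underline g_n(x)-\theta\geq\big(\bE_x\Psi_n(X_1)-C_2n\eta-(C+1)\eta\big)h_{n+1}(x),\]
and $\bE_x\Psi_n(X_1)=\Psi_{n+1}(x)$. Hence $\cT\underline g_n\geq\underline g_{n+1}$.

As $g\geq\underline g_0$, we get $\cT^ng\geq\underline g_n$ for all $n$. For $n=n^-$ one has $C_2n\eta\leq\Pi^-/2$ and $0\leq\gamma n-V(D)\leq2\sqrt L$. On $\{|V-V(D)|\leq\alpha L\}$ we conclude that $\cT^ng\geq\frac12\Pi^-h_n\geq N^{-1/2}e^{V(D)-V}$. $\Box$

\subsection{Passage to the Brownian limit}

We first control the blocks where the medium fluctuates unusually fast.

\begin{lem}\label{lemUI}
For $1\leq\rho\leq\sqrt L$, one has $\PP(-\log\Pi^->C\rho^2)\leq C\rho e^{-c\rho}$.
\end{lem}

\noindent {\bf Proof.}
The pairs $(n,x)$ in the definition of $\Pi^-$ satisfy $cL^2\leq n\leq CL^2$, $|x-D|\leq CL$ and $|z(n,x)|\leq2\alpha L$. The drift of $X$ is bounded. So, if $C_3$ is large, $X$ leaves $I=[-C_3L^2,C_3L^2]$ before time $n$ with probability at most $e^{-L^2}$.

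By Lemma \ref{lemwall} and Azuma's maximal inequality, outside a set of media of probability $C\rho e^{-c\rho}$, the function $W$ oscillates by at most $\alpha L/10$ on each subinterval of $I$ of length $L^2/\rho$. Mollifying at this scale provides a function $\tilde W$ on $\R$ such that
\[|\tilde W-W|\leq\alpha L/10\ \hbox{on}\ I,\qquad|\tilde W'|+|\tilde W''|\leq C\rho/L .\]
Consider the process
\[\Xi_s=\tilde W(X_s)-\tilde W(x)+\gamma M_s+\frac sn\,z(n,x).\]
Its drift is bounded by $C\rho/L$. By (\ref{boundU}) and (\ref{martM}), its diffusion coefficient lies between two positive constants. By Lemma \ref{lemsteer}, $|\Xi|<\alpha L/2$ on $[0,n]$ with probability at least $e^{-C\rho^2}$. If in addition $X$ stays in $I$, then (\ref{phase}) shows that $z(n-s,X_s)$ stays within $\alpha L$ of $(1-s/n)z(n,x)$. Thus $\Psi_n(x)\geq e^{-C\rho^2}-e^{-L^2}$. $\Box$

\begin{prop}\label{propblock}
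As $\epsilon\to0$,
\[\gamma\,\EE n^+\geq\mu D+\EE[-\log Q_K(1+2\alpha)]-\gamma+o(1),\]
\[\gamma\,\EE n^-\leq\mu D+\EE[-\log q_K]+\log2+\gamma+o(1).\]
\end{prop}

\noindent {\bf Proof.}
By Lemma \ref{lemwall} and the invariance principle for martingales \cite{HH}, the function $s\mapsto(W(D-sL^2)-W(D))/L$ converges in law, locally uniformly, to a two-sided Brownian motion $w$ of variance $\varsigma^2$. By the ergodic theorem, $L^{-2}(V,U,Y)(sL^2)$ converges locally uniformly to $(\mu,\mu',\mu'')s$. Along any sequence $\epsilon\to0$, Skorokhod's theorem lets us couple the media so that all these convergences hold almost surely. Fix such a sequence of media.

Take starting points $x=D+O(L)$. On time intervals of length $O(L^2)$, the stochastic integrals in (\ref{martM}) and (\ref{bracketM}) are of order $L$. These two identities give successively
\[X_{\mu'sL^2}=D-sL^2+o(L^2),\qquad[M]_{\mu'sL^2}=-\mu''sL^2+o(L^2),\]
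in $\bP_x$-probability and locally uniformly in $s\geq0$. By (\ref{phase}) and the martingale central limit theorem, the process $L^{-1}Z_{\mu'sL^2}$ converges in law to $w_s+\sigma B_s$.

Since $\mu=\gamma\mu'$, all the durations involved in $\Pi^\pm$ are equivalent to $\mu'KL^2$. Only points $x=D+O(L)$ contribute. Choose nearly optimal pairs $(n,x)$, extract a limit of $z(n,x)/L$, and apply the portmanteau theorem. We obtain almost surely
\[\limsup\Pi^+\leq Q_K(1+2\alpha),\qquad\liminf\Pi^-\geq q_K .\]
As $\EE V(D)=\mu D$, the first claim follows from Fatou's lemma. By Lemma \ref{lemUI}, the variables $\min\{-\log\Pi^-,\sqrt L\}$ are uniformly integrable, and $D\,\PP(\Pi^-<e^{-\sqrt L})\to0$. This gives the second claim. $\Box$

\bigskip

\noindent {\bf Proof of Theorem \ref{thmballistic}.}
Set $J=\lfloor L^2\rfloor$, and let $n_j^\pm$ be the value of $n^\pm$ for the medium seen from $jD$.

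Apply Lemma \ref{lemblockup} to the blocks $j=0,\dots,J-1$. This is legitimate, since further cutting to the left of $jD$ only lowers the scheme. At step $\sum_jn_j^+\leq C_0JD$, the upper scheme lies below $e^{V(JD)-V}$. Because of the cut-off, it then vanishes beyond $R=JD+\lceil CL\rceil$. Hence $\EE\tau_+(R)\geq J\,\EE n^+$.

By Lemma \ref{lemfill}, the lower scheme is ready at $0$ after $O(L)$ steps. Lemma \ref{lemblocklow} then gives $\EE\tau_-(JD)\leq CL+J\,\EE n^-$. Theorem \ref{thmcutoff} yields
\[\frac{\EE n^+}D-O(L^{-3})\leq\frac1{v_\epsilon^+}\leq\frac1{v_\epsilon^-}\leq\frac{\EE n^-}D+O(L^{-3}).\]
Use Proposition \ref{propblock}, then let $K\to+\infty$ with the help of Lemma \ref{lemtube}. As $1/v_0=\mu/\gamma$, all the limit points of $\gamma L^2(1/v_\epsilon^\pm-1/v_0)$ lie between $\Lambda/(1+2\alpha)^2$ and $\Lambda/(1-12\alpha)^2$. Since $\alpha$ is arbitrary,
\[L^2(v_0-v_\epsilon^\pm)\to\frac{v_0^2\Lambda}\gamma=\frac{v_0\Lambda}\mu .\]
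The remaining assertions were proved in Lemmas \ref{lemwall} and \ref{lemtube}. $\Box$

\section{The hopping case}

It remains to prove Theorem \ref{thmhopping}. As $\mu_0'$ is finite, one has as $\delta\downarrow0$
\begin{equation}\label{expandmu}
\mu(\xi_++\delta)=\mu_0+\delta\mu_0'+o(\delta),\qquad\mu'(\xi_++\delta)=\mu_0'+o(1).
\end{equation}
Both bounds involve the first-order continuation of $\mu(\gamma)/\gamma$ to $\gamma=\xi_+-\delta$, namely
\begin{equation}\label{defGamma}
\Gamma(\delta)=\frac{\mu_0-\delta\mu_0'}{\xi_+-\delta},\qquad\frac1{\Gamma(\delta)}=v_0-\frac\Delta{\mu_0^2}\,\delta+O(\delta^2).
\end{equation}

\subsection{Propagation from island to island}

\begin{prop}\label{prophoplow}
Assume that $p>0$. Set $\ell=\lfloor(1-3\alpha)\log L/|\log p|\rfloor$ and $\delta=\pi^2/\ell^2$. Then $1/v_\epsilon^-\leq\Gamma(\delta)+o(\delta)$.
\end{prop}

\noindent {\bf Proof.}
Set $D=\lfloor L^{1-\alpha}\rfloor$ and $d=\lceil L^{1-2\alpha}\rceil$. Let $\hat n$ be the least integer such that $e^{\hat n\cL}\one_{[0,1]}\geq2$ on $[D,D+1]$. Since $\xi\geq\xi_-$, one has $\hat n\leq CD=o(L)$. So (\ref{flow2}) and (\ref{schemeflow}) give
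\[\cT^{\hat n}\big(N^{-1/2}\one_{[0,1]}\big)\geq N^{-1/2}\one_{[D,D+1]}.\]
Iterating $J=\lfloor L^2\rfloor$ times yields $\EE\tau_-(JD)\leq J\,\EE\hat n$. By Theorem \ref{thmcutoff}, it suffices to show that $\EE\hat n\leq D(\Gamma(\delta)+o(\delta))$.

As $p^\ell\geq L^{-1+3\alpha}$, with probability at least $1-\exp(-L^{\alpha/2})$ the interval $[0,d]$ contains $\ell$ consecutive cells where $\xi=\xi_+$. Assume that this is the case. The sine arch supported by this island, multiplied by $e^{(\xi_+-\delta)t}$, is a subsolution of the linear equation. We allow a time $d$ to reach the island and a time $d$ to leave it, and bound $e^{d\cL}$ from below by $H_d$. This gives
\begin{equation}\label{wait}
e^{s\cL}\one_{[0,1]}\geq e^{(\xi_+-\delta)s-Cd}\quad\hbox{on}\ [-d,d],\ \hbox{for all}\ s\geq2d .
\end{equation}

Next take $\gamma=\xi_++\delta$, $t=U(D)$ and $x\in[D,D+1]$. By (\ref{martM}), $U(X_t)=U(x)-U(D)+M_t$. By (\ref{boundU}), $|X_t|\leq C(\delta^{-1/2}+|M_t|)$ and $\bE_xM_t^2\leq D\delta^{-3/2}$. Hence $|X_t|\leq d$ with probability at least $1/2$, and (\ref{doob}) gives
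\begin{equation}\label{travel}
e^{t\cL}\one_{[-d,d]}\geq e^{-W(D)-Cd}\quad\hbox{on}\ [D,D+1].
\end{equation}
Combining (\ref{wait}) and (\ref{travel}), we get
\[\hat n\leq U(D)+\frac{W(D)_+}{\xi_+-\delta}+Cd .\]
Now $\EE W(D)\geq\Delta D>0$. By Lemma \ref{lemwall}, $\EE W(D)_+\leq\EE W(D)+C\sqrt D/\delta$. As $\delta$ is of order $(\log L)^{-2}$, both $d$ and $\sqrt D/\delta$ are $o(\delta D)$, and so is the contribution of the media without island. Therefore
\[\frac{\EE\hat n}D\leq\mu'(\gamma)+\frac{\mu(\gamma)-\gamma\mu'(\gamma)}{\xi_+-\delta}+o(\delta)=\frac{\mu(\gamma)-2\delta\mu'(\gamma)}{\xi_+-\delta}+o(\delta).\]
We conclude with (\ref{expandmu}). $\Box$

\subsection{Supersolutions below the top of the spectrum}

Fix $p'\in(p,1)$ and set
\[R=\lceil L^{1+\alpha}\rceil,\quad R'=R+\lceil L\rceil,\quad\ell=\Big\lceil\frac{(1+2\alpha)\log L}{|\log p'|}\Big\rceil,\quad\delta=(1-\alpha)\frac{\pi^2}{\ell^2}.\]
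Let $\zeta=\xi_+-\xi\geq0$, and let $0<\lambda_1<\lambda_2<\dots$ be the Dirichlet eigenvalues of $-\partial_{xx}+\zeta$ on $(0,R')$. We begin with a classical estimate of Lifshitz type (see \cite{PF}).

\begin{lem}\label{lemLifshitz}
With probability tending to $1$, one has $\lambda_1\geq(1+\alpha/2)\delta$.
\end{lem}

\noindent {\bf Proof.}
Choose $a>0$ such that $\PP(\xi_0>\xi_+-a)\leq p'$, and call a cell an obstacle if $\zeta\geq a$ there. With probability $1-O(L^{-\alpha})$, any $\ell$ consecutive cells of $[-2\ell,R'+2\ell]$ contain an obstacle. Take $f\in H^1_0(0,R')$, extended by $0$, and cut the line at the centers of the obstacles. Let $I$ be one of the pieces that meet $(0,R')$, and $I'$ the union of its two extreme half-cells. Then $|I|\leq\ell$. Each half-cell contains a point where $f^2\leq2\int_{I'}f^2$. Between these two points, apply Wirtinger's inequality to $f$ minus its affine interpolation. This gives
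\[\|f\|_{L^2(I)}\leq\frac\ell\pi\|f'\|_{L^2(I)}+C\sqrt\ell\,\|f\|_{L^2(I')}.\]
By the Cauchy--Schwarz inequality, $\int_If^2\leq(\ell^2/\pi^2+C\ell)\int_I(f'^2+\zeta f^2)$. It remains to sum over the pieces. $\Box$

\bigskip

For $\nu>-\lambda_1$, let $S_\nu$ solve $S''=(\zeta+\nu)S$ with $S(0)=0$ and $S'(0)=1$. Set $F(\nu)=\log S_\nu(R')$. The function $\nu\mapsto S_\nu(R')$ is entire of order $1/2$, with simple zeros at the points $-\lambda_k$. By Hadamard's theorem,
\begin{equation}\label{hadamard}
F(\nu)=F(0)+\sum_k\log(1+\nu/\lambda_k).
\end{equation}
Thus $F$ is increasing and concave. For $\nu\in(0,1]$ and $V=V_{\xi_++\nu}$, one has
\[S_\nu(x)=e^{V(x)}\int_0^xe^{2(V(y)-V(x))}dy .\]
As $0<V'\leq C$, this gives
\begin{equation}\label{FV}
F(\nu)=V_{\xi_++\nu}(R')+O(\log L).
\end{equation}

\begin{lem}\label{lemhopup}
If $|\nu|\leq\delta$ and $\nu>-\lambda_1$, then $\tau_+(R)\geq F(\nu)/(\xi_++\nu)-CL$.
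\end{lem}

\noindent {\bf Proof.}
Let $\varphi\geq0$ solve $\varphi''=(\zeta+\nu)\varphi$ on $(0,R')$, with $\varphi(0)=1$ and $\varphi(R')=0$. Its Wronskian with $S_\nu$ gives $\varphi'(R')=-e^{-F(\nu)}$. Hence $\varphi\leq e^{CL-F(\nu)}$ on $[R,R']$. The function
\[\bar g(t,x)=e^{(\xi_++\nu)t}\varphi(x)+e^{\xi_+(t+1)-L^2/4}\]
is a supersolution on $(0,R')$, and $\bar g(t,0)\geq1$.

Assume that the upper scheme satisfies $g_n\leq\bar g(n,\cdot)$ on $(0,R')$ and $g_n=0$ on $(R,+\infty)$. This is true for $n=0$. For $s\leq1$, one has $\Phi_sg_n\leq e^{\xi_+-L^2/4}$ on $[R',+\infty)$. So $\Phi_1g_n\leq\bar g(n+1,\cdot)$ on $(0,R')$, by the maximum principle. Suppose that $n+1\leq F(\nu)/(\xi_++\nu)-CL$, with $C$ large. Then $n+1\leq C_0R=o(L^2)$, because $F(\nu)\leq F(\delta)\leq2\sqrt{\xi_+}R$. Hence $\Phi_1g_n\leq N^{-2}$ on $(R,+\infty)$, and this part is cut off. The two assumptions thus hold at step $n+1$. $\Box$

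\begin{prop}\label{prophopup}
With the above value of $\delta$, one has $1/v_\epsilon^+\geq\Gamma(\delta)+o(\delta)$.
\end{prop}

\noindent {\bf Proof.}
We estimate $F(-\delta)$ by extrapolating from positive values of $\nu$. Set
\[\Sigma=2F(2\delta)-F(\delta)-F(3\delta)\geq0 .\]
By (\ref{hadamard}), $F''(\nu)=-\sum_k(\lambda_k+\nu)^{-2}$. On the event of Lemma \ref{lemLifshitz}, the ratio of two values of $F''$ on $[-\delta,3\delta]$ is therefore bounded by a constant that depends only on $\alpha$. Hence $\delta^2|F''|\leq C\Sigma$ on this interval, and
\[F(-\delta)\geq G:=3F(\delta)-2F(2\delta)-3C\Sigma .\]
On that event, Lemma \ref{lemhopup} with $\nu=-\delta$ gives $\tau_+(R)\geq G/(\xi_+-\delta)-CL$.

On its complement we use the lemma with $\nu=\delta$. As $G\leq F(\delta)$ and $0\leq F(\delta)\leq CR$, we get the same inequality with an extra error $C\delta R$. This complement has probability $o(1)$, and $L=o(\delta R)$. Therefore
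\[\EE\tau_+(R)\geq\frac{\EE G}{\xi_+-\delta}+o(\delta R).\]
By (\ref{FV}) and (\ref{expandmu}), $\EE F(k\delta)=R(\mu_0+k\delta\mu_0'+o(\delta))$ for $k=1,2,3$. So $\EE\Sigma=o(\delta R)$ and $\EE G=R(\mu_0-\delta\mu_0'+o(\delta))$. Theorem \ref{thmcutoff} ends the proof. $\Box$

\bigskip

\noindent {\bf Proof of Theorem \ref{thmhopping}.}
Proposition \ref{prophopup} and (\ref{defGamma}) give
\[\liminf_{\epsilon\to0}\ (\log L)^2(v_0-v_\epsilon^+)\geq\frac\Delta{\mu_0^2}\,\frac{(1-\alpha)\pi^2(\log p')^2}{(1+2\alpha)^2}.\]
If $p>0$, Proposition \ref{prophoplow} gives
\[\limsup_{\epsilon\to0}\ (\log L)^2(v_0-v_\epsilon^-)\leq\frac\Delta{\mu_0^2}\,\frac{\pi^2(\log p)^2}{(1-3\alpha)^2}.\]
Let $\alpha\to0$ and $p'\downarrow p$, and recall that $v_\epsilon^-\leq v_\epsilon^+$. $\Box$

\end{document}
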